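\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\E}{\mathcal E}
\renewcommand{\H}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\renewcommand{\P}{\mathcal P}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Z}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\mathbin{\bar\otimes}}
\newcommand{\qto}{\rightsquigarrow}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{example}{Example}

\begin{document}
\title[Complete isomorphisms of group factors]{Complete isomorphisms of group factors and quantum graph homomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify a family of non-injective $\mathrm{II}_1$ factors up to completely bounded linear isomorphism, assuming neither small distortion nor weak-$*$ continuity. The factors come from graph products of a hyperbolic group with property (T) and are indexed by finite graphs. All of them are isomorphic to $B(\ell^2)$ as Banach spaces. Two of them are completely isomorphic exactly when there are approximate quantum homomorphisms between the graphs in both directions. We also show that the number of factors in a product of such hyperbolic groups is an invariant of the complete isomorphism class of its von Neumann algebra, and of its reduced $C^*$-algebra.
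\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be an uncountable compact metrizable space. By the Banach--Stone theorem, the isometry class of $C(X)$ determines its multiplication. By Milutin's theorem, its isomorphism class does not depend on $X$ at all.

The first fact has a far-reaching non-commutative version. The boundary theory of Arveson \cite{Arv} and Hamana \cite{Ham} recovers a $C^*$-algebra from the completely isometric structure of a unital operator space. Clou\^atre and Ramsey \cite{CR} sought a completely bounded form of this theory. They found that the extremal completely bounded maps are usually not multiplicative, and they passed to a smaller class of maps to obtain $C^*$-envelopes. These envelopes are invariant under what they call $\mathscr P$-isomorphisms, which are in particular complete isometries. A basic question remains: how much multiplicative structure does an \emph{arbitrary} complete isomorphism preserve? We study it for $C^*$-algebras and von Neumann algebras, which are their own envelopes.

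The classical answers resemble Milutin's theorem. Christensen and Sinclair \cite{CS1} showed that all infinite-dimensional injective factors with separable predual are completely isomorphic. Kirchberg \cite{Kir} did the same for separable nuclear $C^*$-algebras that are not of type I, and Arias \cite{Ari} for the free group factors. In the other direction, injectivity is an invariant by work of Christensen--Sinclair, Pisier and Haagerup (see \cite{CS2,Pis1,Pis2}). There is rigidity when the distortion is close to $1$ \cite{RR}, and for preduals of injective factors \cite{HM}. The matrix norms are essential: Pisier \cite{Pis2} proved that many non-injective factors are isomorphic to $B(\ell^2)$ as Banach spaces.

We show that complete isomorphisms detect patterns of commutation between non-amenable subalgebras, and for one family of factors we determine exactly what they detect. The answer uses the quantum homomorphisms of Man\v cinska and Roberson \cite{MR}, in the locally commuting form of \cite{ABSZ}. Let $G$ and $H$ be finite graphs. A \emph{quantum homomorphism} from $G$ to $H$ is a family of projections $(p_{v,a})_{v\in G,a\in H}$ in a non-zero von Neumann algebra such that $\sum_a p_{v,a}=1$ for every $v$ and, whenever $v\sim w$,
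\[
p_{v,a}p_{w,b}=p_{w,b}p_{v,a}\ \text{ for all }a,b,\qquad p_{v,a}p_{w,b}=0\ \text{ if }a\not\sim b.
\]
We write $G\qto H$ if there is one in an ultrapower $R^\omega$ of the hyperfinite $\mathrm{II}_1$ factor.

Fix an infinite, torsion-free, residually finite hyperbolic group $K$ with property (T), such as a torsion-free cocompact lattice in $\mathrm{Sp}(2,1)$. For a countable graph $X$, let $\Gamma_X$ be the graph product of copies of $K$ over $X$. For a finite graph $G$, let $\widehat G$ be the disjoint union of one copy of each finite graph that has a homomorphism to $G$, and put
\[
\M(G)=L(\Gamma_{\widehat G})\vt R.
\]
For operator spaces, $E\preceq F$ means that $E$ is completely isomorphic to a completely complemented subspace of $F$. Our main result is the following.

\begin{theorem}\label{T:A}
Let $G$ and $H$ be finite graphs. Then, the following statements hold.
\begin{enumerate}
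\item We have $\M(G)\preceq\M(H)$ if and only if $G\qto H$.
\item The factors $\M(G)$ and $\M(H)$ are completely isomorphic if and only if $G\qto H$ and $H\qto G$.
\item As a Banach space, $\M(G)$ is isomorphic to $B(\ell^2)$.
\end{enumerate}
\end{theorem}

The obstruction behind this theorem applies to other graph products as well (Theorem \ref{T:rigid}). For complete graphs it gives a linear counterpart of the bound of Ozawa and Popa \cite{OP} on the number of tensor factors.

\begin{theorem}\label{T:B}
Let $\Gamma$ be a direct product of $m$ icc groups with property (T), and let $\Lambda$ be a direct product of $n$ hyperbolic groups. If $L(\Gamma)\preceq L(\Lambda)$, then $m\leq n$. Moreover, no two of the factors $L(K^n)$, $n\geq1$, are completely isomorphic, and neither are any two of the algebras $C^*_r(K^n)$.
\end{theorem}

Infinite graphs yield a real-valued invariant, which separates uncountably many operator space structures on a single Banach space.

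\begin{theorem}\label{T:C}
There are countable graphs $X_t$, $1/2<t<3/4$, such that the factors $L(\Gamma_{X_t})$ are all isomorphic to $B(\ell^2)$ as Banach spaces, while no two are completely isomorphic. No two of the algebras $C_r^*(\Gamma_{X_t})$ are completely isomorphic either.
\end{theorem}

The paper is arranged as follows. Section \ref{S:prelim} fixes notation, and Section \ref{S:graph} contains the harmonic analysis on graph products. In Section \ref{S:mult} we extract from a completely bounded factorization a representation in a tracial ultrapower which has a completely bounded lifting. We would like to apply Ozawa's solidity argument \cite{Oz1} to this representation, but that argument has no uniformity along an ultrapower. Section \ref{S:amp} overcomes this obstacle by means of property (T) and a symmetric zero-sum game. The quantum homomorphism is constructed in Section \ref{S:rigid}. Section \ref{S:class} proves the converse and the three theorems above.

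\section{Preliminaries}\label{S:prelim}

\subsection{Complete retractions and multipliers}
Groups are countable, and icc groups are non-trivial. We fix a free ultrafilter $\omega$ on $\mathbb N$, and ``for most $n$'' refers to $\omega$. General background can be found in \cite{BO}.

The relation $E\preceq F$ holds exactly when $\id_E$ factors through $F$ by completely bounded maps. For a von Neumann algebra $N$ we put $N^\infty=N\vt B(\ell^2)$. This algebra contains $\ell^\infty(N^\infty)$ as the range of a conditional expectation.

The \emph{Schur norm} of a kernel is the least $C$ for which it can be written as $\langle\eta(t),\xi(s)\rangle$ with $\|\xi(s)\|^2,\|\eta(t)\|^2\leq C$. The \emph{multiplier norm} of a function $\varphi$ on a group $\Lambda$ is the Schur norm of $\varphi(s^{-1}t)$. It dominates the completely bounded norm of the normal map $m_\varphi(a\lambda_g)=\varphi(g)a\lambda_g$ on any von Neumann crossed product by $\Lambda$. The group is \emph{weakly amenable} if $1$ is a pointwise limit of finitely supported functions with bounded multiplier norms.

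\begin{lemma}\label{L:cstar}
If $\Gamma,\Lambda$ are weakly amenable and $C_r^*(\Gamma)\preceq C_r^*(\Lambda)$, then $L(\Gamma)\preceq L(\Lambda)^\infty$.
\end{lemma}
\begin{proof}
Let $vu=\id$ be the factorization, and let $m_j,m_j'$ be the approximating multipliers for $\Gamma,\Lambda$. The point weak-$*$ limit $v'=\lim_\omega vm'_j:L(\Lambda)\to L(\Gamma)$ extends $v$. The maps $x\mapsto(um_j(x))_j$ and $(y_j)\mapsto\lim_\omega v'(y_j)$ factor the identity of $L(\Gamma)$ through $\ell^\infty(L(\Lambda))$.
\end{proof}

\subsection{Bimodules and elementary maps}
Let $(N,\tau)$ be a tracial von Neumann algebra. A vector $\xi$ in an $N$-bimodule is \emph{subtracial} if $\|a\xi\|,\|\xi a\|\leq\|a\|_2$ for all $a\in N$. It defines a subunital, trace-decreasing, completely positive map $\Phi_\xi$ by
\[
\tau(\Phi_\xi(a)b)=\langle a\xi b,\xi\rangle.
\]
Conjugation and fusion of vectors correspond to taking $L^2$-adjoints and compositions of maps. In a Hilbert space ultraproduct of bimodules, the classes of sequences of subtracial vectors form a closed convex set. Its closed span is an $N^\omega$-bimodule.

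An \emph{elementary map} is a finite sum $\Phi=\sum_i k_i\otimes k_i^*$ with $k_i\in N$. It acts on $N$, and on any bimodule, by $\xi\mapsto\sum_i k_i\xi k_i^*$. If the tensor is invariant under the flip, then by taking real and imaginary parts we may choose the $k_i$ self-adjoint. If in addition $\Phi(1)\leq1$, we call $\Phi$ \emph{admissible}.

Let $\P\supset N$ be semifinite, and let $\|\Phi\|_\P$ be the norm of $\Phi$ on $L^2(\P)$. This norm is submultiplicative and is at most $1$ for admissible maps. It can be tested on positive vectors, so $\|\Phi\|_\P\leq\|\Psi\|_\P$ if $\Psi-\Phi$ preserves positivity. A theorem of Pisier \cite{Pis1} says that $\|\Phi\|_\P^{1/2}$ is the norm of $(k_i)$ in the complex interpolation space halfway between the row and column norms over $\P$. Hence, if $m:\P\to\P$ is completely bounded, then
\begin{equation}\label{E:pisier}
\Big\|\sum_i m(k_i)\otimes m(k_i)^*\Big\|_\P\leq\|m\|_{cb}^2\Big\|\sum_i k_i\otimes k_i^*\Big\|_\P .
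\end{equation}

A group with property (T) has a finite generating set $\Sigma$ and a constant $\kappa>0$ with the following property. For every unitary representation $\sigma$, with $P$ the projection onto the invariant vectors,
\begin{equation}\label{E:T}
\kappa^2\|\xi-P\xi\|^2\leq\sum_{s\in\Sigma}\|\sigma(s)\xi-\xi\|^2 .
\end{equation}
Consequently, for each $\eps>0$ there is a symmetric finitely supported probability measure $\nu$ with $\|\sigma(\nu)-P\|<\eps$ for all $\sigma$. We call $\nu$ an \emph{$\eps$-Kazhdan measure}.

\subsection{Graph products}
Graphs are simple and non-empty, and are identified with their vertex sets. Let $\Lambda$ be the graph product of groups $K_x$ over a countable graph $X$. Thus $\Lambda$ is the free product of the $K_x$ modulo the relations $[K_x,K_y]=1$ for $x\sim y$.

We use the following facts from \cite{Gre}. A \emph{syllable} is a non-trivial element of some $K_x$. Each $g\in\Lambda$ is a product of a minimal number $n(g)$ of syllables, and this reduced word is unique up to exchanging consecutive syllables at adjacent vertices. Multiplying on one side by a syllable at $x$ creates, deletes or changes one syllable at $x$, which can be placed at that end of the word. If all $K_x$ are residually finite, then so is $\Lambda$.

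For $Z\subset X$, let $\Lambda_Z$ be generated by the $K_x$ with $x\in Z$. Applying the natural retraction $\Lambda\to\Lambda_Z$ shows that
\begin{equation}\label{E:parabolic}
\Lambda_Z\cap g\Lambda_{Z'}g^{-1}\ \text{ is conjugate to a subgroup of }\ \Lambda_{Z\cap Z'}.
\end{equation}

Let $C_x$ be generated by the $K_y$ with $y\sim x$. If $B\subset X$ contains no edge, then $\Lambda$ is the fundamental group of a star of groups with centre $\Lambda_{X\setminus B}$, edge groups $C_x$ and leaf groups $C_x\times K_x$ for $x\in B$. Its Bass--Serre tree $T_B$ has \emph{white} vertices $go$, where $o=\Lambda_{X\setminus B}$, and \emph{black} vertices $g(C_x\times K_x)$. The neighbours of the latter are the distinct vertices $gko$, $k\in K_x$. The \emph{relative position} of $gko$ and $gk'o$ is $k^{-1}k'$. The relative positions along the geodesic from $so$ to $to$ are the syllables of $s^{-1}t$ at vertices of $B$, which we call its \emph{$B$-syllables}.

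If all $K_x$ are icc, then so is $\Lambda$. Indeed, let $g$ have a syllable at $x$. Either $g$ lies in $C_x\times K_x$ and has non-trivial second coordinate, or it moves the black vertex $C_x\times K_x$ of $T_{\{x\}}$, which is the only fixed vertex of each non-trivial element of $K_x$. In both cases $g$ has infinitely many conjugates under $K_x$.

\section{Harmonic analysis on graph products}\label{S:graph}

We begin with multipliers that have a local factorization. They are built from Hankel matrices as in \cite{HSS}; see also \cite{Rec}.

\begin{lemma}\label{L:local}
Let $\Lambda$ be a graph product over a finite graph $X$. Then $1$ is a pointwise limit of functions $\varphi$ of the following kind. There are a number $D$, a set $Z$, a map $z\mapsto\hat z$ from $Z$ to $\Lambda$, and unit vectors $\xi(s),\eta(s)\in\ell^2(Z)$ such that
\[
\varphi(s^{-1}t)=\langle\eta(t),\xi(s)\rangle,\qquad \xi_z(s)=\eta_z(s)=0\ \text{ if }\ n(\hat z^{-1}s)>D.
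\]
In particular, $\varphi$ has multiplier norm at most $1$ and vanishes where $n(g)>2D$.
\end{lemma}
\begin{proof}
Fix $x\in X$ and attach a ray to $T_{\{x\}}$. For a vertex $u$, let $u=u_0,u_1,\ldots$ be the path from $u$ to the end of this ray. Given $0<r<1$ and $d\in\mathbb N$, consider the matrix $h_{ij}=(1-r^2)r^{i+j}1_{i+j\leq d}$, where $i,j\geq0$. Its trace norm tends to $1$ as $d\to\infty$. Write $h_{ij}/\|h\|_1=\langle b_j,a_i\rangle$ with $\sum\|a_i\|^2=\sum\|b_j\|^2=1$ and $a_i=b_i=0$ for $i>d$. If $u,u'$ are at distance $l$, then
\[
\Big\langle\sum_j\delta_{u'_j}\otimes b_j,\sum_i\delta_{u_i}\otimes a_i\Big\rangle=\frac{1-r^2}{\|h\|_1}\sum_{m\geq0}r^{l+2m}1_{l+2m\leq d}.
\]
This depends only on $l$, and tends to $1$ as $d\to\infty$ and then $r\to1$.

Take $u=so$ and $u'=to$, and form the tensor product over $x\in X$. If a coordinate $z$ is non-zero in a vector attached to $s$ and in one attached to $t$, then $so$ and $to$ are within distance $2d$ in every tree, so $n(s^{-1}t)\leq d|X|$. We let $\hat z$ be any such $s$.
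\end{proof}

For the rest of this section, and again in Section \ref{S:rigid}, we assume the following.
\begin{itemize}
\item[$(*)$] $X$ is a countable graph with a homomorphism $c:X\to H$ to a finite graph, and $\Lambda$ is a graph product over $X$ of icc hyperbolic groups lying in finitely many isomorphism classes.
\end{itemize}
For $S\subset H$ we write $\Lambda_S$ for $\Lambda_{c^{-1}(S)}$. No fibre $c^{-1}(b)$ contains an edge.

The permanence results of \cite{RX,Rec} require vertex groups with Cowling--Haagerup constant $1$, so we prove the statement that we need.

\begin{lemma}\label{L:wa}
Under $(*)$, the group $\Lambda$ is weakly amenable.
\end{lemma}
\begin{proof}
Give isomorphic vertex groups the same word length. By \cite{Oz2}, the functions $\theta^{|k|}$, $0<\theta<1$, have uniformly bounded multiplier norms on the vertex groups, and the indicator of the sphere of radius $l$ has norm $O(l+1)$. Let $\varphi(k)=\theta^{|k|}1_{|k|\leq d}$, with $d$ large in terms of $\theta$. Then the kernel
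\[
\varphi(k^{-1}k')-\varphi(k)\varphi(k')
\]
has Schur norm at most a constant $C$. As $\theta\to1$ and $\theta^d\to0$, it tends to $0$ uniformly on any fixed finite set of rows and columns, so that part of it tends to $0$ in Schur norm.

Fix $0<r<1$ and an integer $m\geq(1-r)^{-1}$. We can therefore choose such functions $\varphi_1,\ldots,\varphi_m$ in turn, with $\theta_j\geq r$ and $m=d_0<d_1<\cdots<d_m$, so that the $j$-th kernel factors through vectors whose squared norms at $k$ are at most $1-r+C1_{|k|>d_{j-1}}$. Put $\phi_j=r\varphi_j+(1-r)\delta_1$. For $k,k'\neq1$, the kernel $\gamma_j(k,k')=\phi_j(k^{-1}k')-\phi_j(k)\phi_j(k')$ equals
\[
r\big(\varphi_j(k^{-1}k')-\varphi_j(k)\varphi_j(k')\big)+(1-r)\delta_{k,k'}+r(1-r)\varphi_j(k)\varphi_j(k').
\]
It thus factors with squared norms at most $3(1-r)+C1_{|k|>d_{j-1}}$.

Let $B=c^{-1}(b)$, and let $\psi_j(g)$ be the product of the values of $\phi_j$ on the $B$-syllables of $g$. We view $\psi_j$ as a kernel on the white vertices of $T_B$, which we root at $o$. A telescoping sum gives
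\[
\psi_j(u,u')=\psi_j(o,u)\psi_j(o,u')+\sum_Q\psi_j(u_Q,u)\,\psi_j(u'_Q,u')\,\gamma_j(k_Q,k'_Q).
\]
Here $Q$ runs over the black common ancestors of $u$ and $u'$, the vertex $u_Q$ is the child of $Q$ towards $u$, and $k_Q$ is the relative position of the parent of $Q$ and $u_Q$. Let $k_1,k_2,\ldots$ be the elements $k_Q$ met on the way from $u$ to $o$. The formula factors $\psi_j$ through vectors whose squared norms at $u$ are at most
\[
1+\sum_i\Big(\prod_{l<i}\phi_j(k_l)^2\Big)\big(3(1-r)+C1_{|k_i|>d_{j-1}}\big)\leq4+C+C\sum_ir^{i-1}1_{d_{j-1}<|k_i|\leq d_j}.
\]
We used that the product vanishes after the first index with $|k_i|>d_j$. Hence $\frac1m\sum_j\psi_j$ has multiplier norm at most $4+2C$. It tends to $1$ pointwise as $r\to1$.

Multiply these functions over $b\in H$. Then multiply by a function from Lemma \ref{L:local} for a large finite subgraph, extended by zero. The result is finitely supported and has multiplier norm at most $(4+2C)^{|H|}$.
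\end{proof}

The next lemma is a form of relative bi-exactness. Closely related statements appear in \cite{Hos}, and the weights are modelled on Ozawa's treatment of wreath products \cite[Section 15.3]{BO}.

\begin{lemma}\label{L:array}
Assume $(*)$, let $b\in H$ and let $S$ be the set of neighbours of $b$. There are a countable $\Lambda$-set $Y$, whose stabilizers are conjugate into $\Lambda_S$, and unit vectors $\eta(g)\in\ell^2(Y)$ with the following property. For all $s,t\in\Lambda$ and $\eps>0$, the set
\[
\{g\in\Lambda:\|\eta(sgt)-s\eta(g)\|>\eps\}
\]
is covered by finitely many sets of the form $g'\Lambda_{H\setminus b}g''$.
\end{lemma}
\begin{proof}
We may assume that $B=c^{-1}(b)$ is non-empty. Put $Y=\bigsqcup_{x\in B}\Lambda/C_x$. Since $K_x$ is hyperbolic, there is a map $\mu:K_x\to\operatorname{Prob}(K_x)$ such that $\|\mu(skt)-s\mu(k)\|_1\to0$ as $k\to\infty$, for all $s,t\in K_x$ \cite[Sections 5.3 and 15.1]{BO}. We regard $K_x$ as a subset of $\Lambda/C_x$.

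Scale the word lengths of the $K_x$ by distinct positive integers, and let $|g|$ be the sum of the lengths of the syllables of $g$. This is a proper length function on $\Lambda$. The length of a coset is the least length of its elements. For each $B$-syllable $k\in K_x$ of $g$, write a reduced word as $g=pkq$. The cosets $pC_x$ and $C_xq$ do not depend on the word. Summing over the $B$-syllables, define
\[
\zeta(g)=\sum\big(|k|+\min\{|pC_x|,|C_xq|\}\big)\,p\mu(k)\in\ell^1(Y)_+.
\]
If there are $m$ such syllables, then the $j$-th has weight at least $\min\{j,m+1-j\}$. So $m\leq2\|\zeta(g)\|_1^{1/2}$.

Let $s$ be a syllable. In passing from $g$ to $sg$, at most one $B$-syllable is altered. It has trivial prefix and changes from $k$ to $sk$, where $k$ or $sk$ may be $1$. It contributes at most $|s|+|k|\,\|\mu(sk)-s\mu(k)\|_1$ to $\|\zeta(sg)-s\zeta(g)\|_1$, and $|k|\leq\|\zeta(g)\|_1$. Each other $B$-syllable contributes at most $|s|$. Right multiplication is handled in the same way. Hence, for fixed $s,t\in\Lambda$,
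\[
\|\zeta(sgt)-s\zeta(g)\|_1=o(\|\zeta(g)\|_1)\quad\text{as }\|\zeta(g)\|_1\to\infty.
\]
We take $\eta(g)=(\zeta(g)/\|\zeta(g)\|_1)^{1/2}$, and any unit vector if $\zeta(g)=0$.

It remains to cover the set where $\|\zeta(g)\|_1\leq M$. For such $g$, consider the last $B$-syllable with $|pC_x|\leq M$. Since $C_x$ commutes with $k$, we have $pk\in g'\Lambda_{H\setminus b}$ with $|g'|\leq2M$. The next $B$-syllable $k'\in K_{x'}$, with suffix $q'$, satisfies $|C_{x'}q'|\leq M$. So $k'q'\in\Lambda_{H\setminus b}g''$ with $|g''|\leq2M$. If one of these syllables does not exist, take $g'=1$ or $g''=1$ accordingly. In all cases $g\in g'\Lambda_{H\setminus b}g''$.
\end{proof}

\section{Multiplicative maps from complete retractions}\label{S:mult}

We first observe that one of the two maps in a factorization can be made completely positive.

\begin{lemma}\label{L:ucp}
Let $M$ be a $\mathrm{II}_1$ factor with $M\preceq\E=N^\infty$. Then $\id_M=VU$, where $U:M\to\E$ is completely bounded and $V:\E\to M$ is unital and completely positive.
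\end{lemma}
\begin{proof}
Write $\id_M=vu$ with $\|v\|_{cb}=1$, and let $0<\eps<1$. By the Russo--Dye theorem there is a unitary $y\in M_k(\E)$ such that $z=v^{(k)}(y)$ has norm greater than $1-\eps$. Let $z=w|z|$ be the polar decomposition, and let $f=1_{(1-\eps,1]}(|z|)$. After replacing $y$ by a direct sum of copies of itself, we may assume that $(\Tr\otimes\tau)(f)\geq1$. Then there is an isometry $W_2\in M_{k,1}(M)$ with range under $f$, and $W_1=wW_2$ is also an isometry. Put
\[
v_\eps(a)=W_1^*v^{(k)}(ya)W_2,\qquad u_\eps(x)=y^*u^{(k)}(W_1xW_2^*).
\]
Then $v_\eps u_\eps=\id_M$, $\|u_\eps\|_{cb}\leq\|u\|_{cb}$, $\|v_\eps\|_{cb}\leq1$ and $\|v_\eps(1)-1\|\leq\eps$.

Identify $M_k(\E)$ with $\E$. Let $U=(u_{1/n})_n$, with values in $\ell^\infty(\E)\subset\E$. Let $V$ be the conditional expectation onto $\ell^\infty(\E)$ followed by $(a_n)\mapsto\lim_\omega v_{1/n}(a_n)$. This map is unital and completely contractive, hence completely positive.
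\end{proof}

We now produce a multiplicative map. The second step below uses Day's convexity argument and Connes' spectral projection trick \cite{Con}. The third is an instance of double ergodicity in the sense of Kaimanovich \cite{Kai}.

\begin{theorem}\label{T:extract}
Let $\Gamma$ be an icc group and let $N\cong N\vt R$ be a $\mathrm{II}_1$ factor with $L(\Gamma)\preceq N^\infty$. Then there are a non-zero projection $e\in N^\omega$ and maps $U_n:L(\Gamma)\to N$ with $\sup_n\|U_n\|_{cb}<\infty$ such that
\[
\pi(g)=(U_n(\lambda_g))_n,\qquad g\in\Gamma,
\]
is a unitary representation of $\Gamma$ in $eN^\omega e$.
\end{theorem}
\begin{proof}
Take $\E,U,V$ as in Lemma \ref{L:ucp}. Fix a symmetric probability measure $\mu$ on $\Gamma$ of full support, and put $\nu_n=\frac1n\sum_{j=1}^n\mu^{*j}$. Let $\mathbb M=\lim_\omega\nu_n*\nu_n$, a mean on $\ell^\infty(\Gamma)$. By the mean ergodic theorem, $\mathbb M_g\langle\sigma(g)h,h\rangle=\|Ph\|^2$ for each unitary representation $\sigma$, where $P$ projects onto the invariant vectors.

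\emph{Step 1: an invariant state.} Let $\K$ be the separated completion of $\E\odot L(\Gamma)$ for the inner product $\langle y\otimes a,y'\otimes a'\rangle=\tau(a'^*V(y'^*y)a)$. The algebra $\E$ acts on the left. Let $\Q$ be its commutant, let $\rho(g)\in\Q$ be right multiplication by $\lambda_g^*$, and let $\zeta=1\otimes1$. Then
\begin{equation}\label{E:one}
\langle U(\lambda_g)\rho(g)\zeta,\zeta\rangle=1,\qquad g\in\Gamma.
\end{equation}

For $\xi\in\K$, let $\psi_\xi$ be the vector functional on $\Q$ and let $h_\xi\in L^2(\Q)_+$ represent it. Let $\|\xi\|,\|\xi'\|\leq1$, and let $p\in\Q$ be the support of $(\psi_\xi-\psi_{\xi'})_+$. The Powers--St{\o}rmer inequality gives
\[
\|(1-p)\xi\|^2+\|p\xi'\|^2=\tfrac12\big(\|\xi\|^2+\|\xi'\|^2-\|\psi_\xi-\psi_{\xi'}\|\big)\leq\langle h_\xi,h_{\xi'}\rangle.
\]
Since $p$ commutes with $\E$, it follows that
\begin{equation}\label{E:fid}
|\langle y\xi,\xi'\rangle|\leq2\|y\|\langle h_\xi,h_{\xi'}\rangle^{1/2},\qquad y\in\E.
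\end{equation}

Let $z\in\Q$ be the supremum of the supports of the $\Ad\rho$-invariant normal states. It commutes with $\rho$. For $h=h_{(1-z)\zeta}$ and the conjugation action on $L^2(\Q)$, the vector $Ph$ is positive and invariant. It is therefore supported under $z$, so it is orthogonal to $h$ and must vanish. By \eqref{E:fid}, the vector $(1-z)\zeta$ contributes nothing to the mean of \eqref{E:one}. Thus $\mathbb M_g\langle U(\lambda_g)\rho(g)z\zeta,z\zeta\rangle=1$.

As $\Q'$ is properly infinite, each normal state of $\Q$ has the form $\psi_\eta$, and its support is the projection onto $\overline{\E\eta}$. The supports of the invariant states are upward directed. We can therefore approximate $z\zeta$ by a vector $a\eta$, with $a\in\E$ and $\psi_\eta$ an invariant state.

By invariance, the formula $w_g(q\eta)=q\rho(g)^*\eta$ defines a unitary representation of $\Gamma$ on $\overline{\Q\eta}$. Extending it trivially, we have $w_g\in\Q'$. The vector state $\phi$ of $\eta$ on $\Q'$ is $\Ad w_g$-invariant. With $U'=a^*U(\cdot)a$, we obtain
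\begin{equation}\label{E:corr}
\mathbb M_g\,\phi(U'(\lambda_g)w_g^*)\neq0.
\end{equation}

\emph{Step 2: passage to the trace.} By Kaplansky's density theorem there are unitaries $w_{g,n}\in\E$ such that, for all $g,h\in\Gamma$,
\[
\|\phi\circ\Ad w_{g,n}-\phi\|\to0,\qquad\phi(w_{gh,n}^*w_{g,n}w_{h,n})\to1,
\]
\[
\phi(U'(\lambda_g)w_{g,n}^*)\to\phi(U'(\lambda_g)w_g^*).
\]
On the left sides we may replace $\phi$ by normal states $\phi_n$ of $\E$. Indeed, fix finitely many unitaries $w$, and let $(\phi_i)$ be a net of normal states converging weak-$*$ to $\phi$. By Goldstine's theorem, each $\phi\circ\Ad w-\phi$ is a weak-$*$ limit of normal functionals of no larger norm. These differ from $\phi_i\circ\Ad w-\phi_i$ by a weakly null net in $\E_*$. Mazur's theorem then provides a suitable convex combination of the $\phi_i$.

Write $\phi_n=\Tr(d_n\,\cdot)$, and let $e_n\in\E\vt L^\infty(0,\infty)$ be the projection $t\mapsto1_{(t,\infty)}(d_n)$. Then $\Tr(e_ny)=\phi_n(y)$ for $y\in\E$. Connes' inequality \cite[Lemma 1.2.6]{Con} and the Powers--St{\o}rmer inequality give
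\[
\|w^*e_nw-e_n\|_2^2\leq2\|\phi_n\circ\Ad w-\phi_n\|^{1/2}
\]
for each unitary $w\in\E$. Since $N\cong N\vt R$, the algebra $\E\vt L^\infty(0,\infty)$ has a trace-preserving embedding in $\E$. So its corner at $e_n$ has a unital trace-preserving embedding in $N$. Let $\chi_n:\E\to N$ be the resulting compression.

By the relations above, $\pi_0(g)=(\chi_n(w_{g,n}))_n$ is a unitary representation in $N^\omega$. By \eqref{E:corr}, the function $f_0(g)=(\chi_nU'(\lambda_g))_n$ satisfies $\mathbb M_g\,\tau(f_0(g)\pi_0(g)^*)\neq0$.

\emph{Step 3: averaging the lifting.} Let $\mathcal L$ be the set of functions $g\mapsto(U_n(\lambda_g))_n\in N^\omega$ with $\|U_n\|_{cb}\leq\|U'\|_{cb}$. It is convex and bounded. A diagonal argument shows that it is closed under pointwise $2$-norm limits. Hence it is compact for the pointwise weak topology of $L^2(N^\omega)$. Thus
\[
f(g)=\lim_\omega\sum_{s,t}\nu_n(s)\nu_n(t)\,\pi_0(s)^*f_0(sgt)\pi_0(t)^*
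\]
defines an element of $\mathcal L$, and $\tau(f(1))\neq0$. The function $F(g)=f(g)\pi_0(g)^*$ satisfies
\[
F(g)=\sum_t\mu(t)F(gt),\qquad F(g)=\sum_s\mu(s)\pi_0(s)^*F(sg)\pi_0(s).
\]

Put $d(g)=\sum_t\mu(t)\|F(gt)-F(g)\|_2^2$. By the first identity, $d(g)=\sum_t\mu(t)\|F(gt)\|_2^2-\|F(g)\|_2^2$, so the sequence $\mu^{*n}(d)$ is summable. By the second, $d(g)\leq\sum_s\mu(s)d(sg)$, so this sequence is non-decreasing. Hence $d=0$ and $F$ is a non-zero constant $y$. The second identity and strict convexity show that $y$ commutes with $\pi_0(\Gamma)$.

Choose $y'\in\pi_0(\Gamma)'\cap N^\omega$ so that $e=y'y$ is a non-zero projection. Then $\pi=e\pi_0=y'f$ has the required lifting.
\end{proof}

\section{Amplification in the commutant of a Kazhdan group}\label{S:amp}

Let $N$ be a $\mathrm{II}_1$ factor contained in a semifinite algebra $\P$. Let $r\in N^\omega$ be a non-zero projection, represented by projections $r_n$, and give $A_n=r_nNr_n$ its normalized trace $\tau_n$. Suppose that a group with property (T) has a unitary representation in $rN^\omega r$, and represent the image of $g$ by unitaries $x_{g,n}\in A_n$. With $\Sigma$ as in \eqref{E:T}, define for an elementary map over $A_n$
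\[
\Delta\Big(\sum_ik_i\otimes k_i^*\Big)=\Big(\sum_{s\in\Sigma}\sum_i\|[x_{s,n},k_i]\|_2^2\Big)^{1/2}.
\]
Note that $\Delta^2$ is linear in the tensor, and that $\Delta$ is subadditive on compositions of admissible maps.

Taking powers of a map reduces its norm on $L^2(\P)$, but it also increases $\Delta$. The next theorem reduces the norm as far as we wish while $n$ and the bound on $\Delta$ stay fixed. The use of property (T) to restore almost invariance comes from Kun \cite{Kun}, and was developed for matrix ultraproducts in \cite{ALT}. Repeating such a correction would accumulate errors. We perform it only once, at an equilibrium of a game.

\begin{theorem}\label{T:amp}
Assume that for each $\alpha>0$ and most $n$ there is an admissible map $\Y$ over $A_n$ with
\[
\Delta(\Y)\leq\alpha,\qquad\tau_n(\Y(1))\geq1-\alpha,\qquad\|\Y\|_\P\leq1/12.
\]
Then, for each $\alpha>0$ and most $n$, the following holds. For every $\ell\geq1$ there is an admissible map $\Phi$ over $A_n$ with
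\[
\Delta(\Phi)\leq\alpha,\qquad\tau_n(\Phi(1))\geq1/30,\qquad\|\Phi\|_\P\leq2^{-\ell}.
\]
\end{theorem}
\begin{proof}
We may assume that $\alpha$ is small in terms of $|\Sigma|$ and $\kappa$. Let $\nu$ be an $\eps$-Kazhdan measure, with $\eps$ small in terms of $\alpha$. Given a finite self-adjoint family $k=(k_i)$ in $A_n$ with $\sum k_i^2\leq1$, put
\[
k_i'=\sum_g\nu(g)x_{g,n}k_ix_{g,n}^*.
\]
For most $n$, all such families satisfy
\begin{equation}\label{E:smooth}
\Delta(k')\leq\alpha,\qquad\Big(\sum_i\|k_i'-k_i\|_2^2\Big)^{1/2}\leq\kappa^{-1}\Delta(k)+\alpha.
\end{equation}
Indeed, a sequence of counterexamples would consist of subtracial vectors in $L^2(A_n)\otimes\ell^2$. The group acts unitarily by conjugation on the ultraproduct bimodule, so this would contradict \eqref{E:T} or the choice of $\nu$. Fix $n$ for which \eqref{E:smooth} holds and $\Y$ exists. Fix $\ell$, and drop $n$ from the notation.

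\emph{The game.} A \emph{strategy} is a tuple $(\Phi_1,\ldots,\Phi_\ell)$ of admissible maps such that
\[
\sum_j\Phi_j(1)\leq1,\qquad\Delta\Big(\sum_j\Phi_j\Big)\leq\alpha,\qquad\|\Phi_j\|_\P\leq2^{-j}.
\]
Its \emph{distribution} is given by $\rho_j=\Phi_j(1)$ for $j\geq1$ and $\rho_0=1-\sum_{j\geq1}\rho_j$. The distributions form a non-empty bounded convex subset of $L^2(A)^{\ell+1}$. The bilinear form
\[
\beta(\sigma,\rho)=\sum_{m,l}\sgn(m-l)\tau(\sigma_m\rho_l)
\]
is antisymmetric. Apply the minimax theorem on the closure of this set, and approximate in norm. We obtain a strategy $(\Phi_j)$ whose distribution satisfies
\begin{equation}\label{E:equil}
\beta(\sigma,\rho)\leq\alpha\quad\text{for the distribution $\sigma$ of every strategy.}
\end{equation}
It suffices to prove that $\tau(\rho_\ell)\geq1/30$.

Put $\Phi_0=\rho_0^{1/2}\otimes\rho_0^{1/2}$ and $\Psi=\sum_{j\geq0}\Phi_j$. The map $\Psi$ is admissible and unital. We have $\|[x_s,\rho_0]\|_1\leq2\alpha$, so the Powers--St{\o}rmer inequality gives $\Delta(\Psi)^2\leq\alpha^2+2|\Sigma|\alpha$.

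\emph{Two draws beat one.} The numbers $\tau(\rho_l\Phi_i(\rho_j))$ define a probability measure $\mathbb P$ on triples $(l,i,j)$, which is symmetric in $l$ and $j$. We claim that
\begin{equation}\label{E:two}
\mathbb P(l>\max\{i,j\})\leq13/27.
\end{equation}
Put $a_i=\rho_0+\cdots+\rho_i$, $a_{-1}=0$ and $q_i=1_{[0,1/3]}(a_i)$. For $a\geq0$,
\[
\tau(\min\{a,1/3\})=\min_{0\leq q\leq1}\tau\big(qa+(1-q)/3\big),
\]
and for $a=a_i$ the minimum is attained at $q_i$. Therefore
\[
\tau(q_i\rho_i)\leq\tau(\min\{a_i,1/3\})-\tau(\min\{a_{i-1},1/3\}),
\]
and so $\sum_i\tau(q_i\rho_i)\leq1/3$. As $a_i\geq(1-q_i)/3$, we find
\[
\mathbb P(l\leq i\text{ and }j\leq i)=\sum_i\tau(a_i\Phi_i(a_i))\geq\frac19\sum_i\big(\tau(\rho_i)-2\tau(q_i\rho_i)\big)\geq\frac1{27}.
\]
This event and the events $l>\max\{i,j\}$ and $j>\max\{i,l\}$ are pairwise disjoint. The last two are equally likely, and \eqref{E:two} follows.

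\emph{A reply.} For $1\leq m\leq\ell$, let $\Theta_m$ be the sum of the maps $\Phi_{i_1}\Phi_{i_2}\Y\Phi_{i_3}\Phi_{i_4}$ over all quadruples with
\[
\min\{\ell,1+\max\{i_1,i_2,i_3,i_4\}\}=m.
\]
This condition is invariant under reversal, so $\Theta_m$ is admissible. Moreover $\sum_m\Theta_m=\Psi^2\Y\Psi^2$. The quadruples with maximum $j$ contribute a map dominated by the sum of the four maps obtained from $\Psi^2\Y\Psi^2$ on replacing one $\Psi$ by $\Phi_j$. Its norm is at most $2^{-j}/3$. Hence $\|\Theta_m\|_\P\leq2^{-m}$ for every $m$, including $m=\ell$.

Let $\sigma$ be the distribution of $(\Theta_m)$. The index $m$ is at least $\min\{\ell,1+\max\{i_1,i_2\}\}$. Also, the weights $\tau(\rho_l\Phi_i\Phi_j\Y(1))$ are dominated by those of $\mathbb P$, with a total deficit of at most $\alpha$. By \eqref{E:two},
\begin{equation}\label{E:win}
\beta(\sigma,\rho)\geq1-2\,\mathbb P(l>\max\{i,j\})-\tau(\rho_\ell)-2\alpha\geq\frac1{27}-\tau(\rho_\ell)-2\alpha.
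\end{equation}

The tuple $(\Theta_m)$ may violate the bound on $\Delta$. Write each $\Theta_m$ with self-adjoint coefficients, and replace each coefficient $k$ by $k'$ to obtain $\Theta_m'$. By operator convexity, $\Theta'_m$ is dominated by $\sum_g\nu(g)\Ad x_g\circ\Theta_m\circ\Ad x_g^*$. Together with \eqref{E:smooth}, this shows that $(\Theta_m')$ is a strategy. Its distribution $\sigma'$ satisfies
\[
|\beta(\sigma',\rho)-\beta(\sigma,\rho)|\leq\sum_{m=0}^\ell\|\sigma'_m-\sigma_m\|_1\leq4\big(\kappa^{-1}(4\Delta(\Psi)+\alpha)+\alpha\big).
\]
Combining this with \eqref{E:equil} and \eqref{E:win} gives $\tau(\rho_\ell)\geq1/27-O(\alpha^{1/2})$. The implied constant depends only on $|\Sigma|$ and $\kappa$, so the proof is complete.
\end{proof}

\section{Construction of a quantum homomorphism}\label{S:rigid}

The aim of this section is the following rigidity theorem.

\begin{theorem}\label{T:rigid}
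Let $\Gamma$ be a graph product of icc groups $\Gamma_v$ with property (T) over a finite graph $G$. Let $\Lambda$ and $H$ be as in $(*)$, and put $N=L(\Lambda)\vt R$. If $L(\Gamma)\preceq N^\infty$, then there is a quantum homomorphism from $G$ to $H$ in a corner of $N^\omega$.
\end{theorem}

We fix $e,\pi,U_n$ as in Theorem \ref{T:extract}, and put $Q_v=\pi(\Gamma_v)'\cap eN^\omega e$.

A countable $\Lambda$-set $Y$ has \emph{type} $S\subset H$ if all its stabilizers are conjugate into $\Lambda_S$. Counting measure defines a semifinite trace on
\[
\P_Y=(\ell^\infty(Y)\rtimes\Lambda)\vt R\supset N.
\]
We write $\H_Y=L^2(\P_Y)=\ell^2(Y)\otimes L^2(N)$ and $\|\cdot\|_Y=\|\cdot\|_{\P_Y}$. The bimodule $\H_Y$ is self-conjugate, and $\H_Y\otimes_N\H_{Y'}\cong\H_{Y\times Y'}$. By \eqref{E:parabolic}, a product of sets of types $S$ and $T$ has type $S\cap T$.

Let $\mathcal C_{v,S}$ be the set of $\pi(\Gamma_v)$-bimodule maps on $N^\omega$ of the form $(\Phi_{\xi_n})_n$, where the $\xi_n\in\H_Y$ are subtracial and $Y$ has type $S$. For such a map, $\Phi(e)\in Q_v$. Let $z_{v,S}$ be the supremum of the supports of the elements $\Phi(e)$. The set $\mathcal C_{v,S}$ is stable under $L^2$-adjoints and under composition with $\Ad a$ for contractions $a\in Q_v$. In particular, $z_{v,S}$ is central in $Q_v$. We also have $\mathcal C_{v,S}\circ\mathcal C_{v,T}\subset\mathcal C_{v,S\cap T}$.

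One may think of $z_{v,S}$ as the part on which $\Gamma_v$ is amenable relative to $\Lambda_S$. The first assertion below parallels the intersection property of relative amenability in \cite{PV}.

\begin{lemma}\label{L:support}
We have $z_{v,S}z_{v,T}\leq z_{v,S\cap T}$ and $z_{v,\emptyset}=0$.
\end{lemma}
\begin{proof}
Suppose that $r=z_{v,S}z_{v,T}(e-z_{v,S\cap T})$ is non-zero. Choose $\Psi\in\mathcal C_{v,T}$ with $a=r\Psi(e)r\neq0$. Then choose $\Phi\in\mathcal C_{v,S}$ with $\tau(a\Phi(e))>0$, so that $\Phi^*(a)\neq0$. The map $\Theta=\Phi\Phi^*(r\Psi(\cdot)r)$ lies in $\mathcal C_{v,S\cap T}$, and $\tau(a\Theta(e))=\|\Phi^*(a)\|_2^2>0$. This contradicts $az_{v,S\cap T}=0$.

If $Y$ has type $\emptyset$, then the action is free and $\P_Y$ is injective. So the left and right actions on $\H_Y$ are jointly continuous for the minimal tensor norm \cite{Con}. Let $\Phi=(\Phi_{\xi_n})\in\mathcal C_{v,\emptyset}$, and let $\nu$ be a finitely supported probability measure on $\Gamma_v$. By Fell's absorption principle,
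\[
\tau(\Phi(e))=\lim_\omega\sum_g\nu(g)\langle U_n(\lambda_g)\xi_nU_n(\lambda_g)^*,\xi_n\rangle\leq\sup_n\|U_n\|_{cb}^2\,\|\lambda(\nu)\|.
\]
Since $\Gamma_v$ is not amenable, the right side can be made arbitrarily small.
\end{proof}

Away from $z_{v,S}$, a small perturbation yields an estimate in operator norm.

\begin{lemma}\label{L:expand}
Let $r\in Q_v$ be a projection orthogonal to $z_{v,S}$, represented by projections $r_n$. Let $Y$ have type $S$, and let $\delta>0$. Then there are a symmetric finitely supported probability measure $\nu$ on $\Gamma_v$ and contractions $y_{g,n}=y_{g^{-1},n}^*\in r_nNr_n$ such that
\[
\|(y_{g,n})_n-r\pi(g)\|_2\leq3\delta,\qquad\Big\|\sum_g\nu(g)\,y_{g,n}\otimes y_{g,n}^*\Big\|_Y\leq5\delta\ \text{ for most }n.
\]
\end{lemma}
\begin{proof}
Replacing $Y$ by $Y\times\mathbb N$, we may assume that $\H_Y\cong\H_Y\oplus\H_Y$. Let $\eps=\delta^3$ and let $\nu$ be an $\eps$-Kazhdan measure. Represent $r\pi(g)$ by contractions $x_{g,n}=x^*_{g^{-1},n}$, and put $T_n=\sum\nu(g)x_{g,n}\otimes x_{g,n}^*$.

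Let $\xi$ be the class of a subtracial sequence in $\H_Y$. The projection of $r\xi r$ onto the $\Ad\pi(\Gamma_v)$-invariant vectors lies in the closed convex hull of its orbit, so it is again such a class. It defines $\Phi\in\mathcal C_{v,S}$ with $\Phi(e)\leq r$, and therefore it is zero. It follows that for most $n$, the self-adjoint contraction $T=T_n$ satisfies $|\langle T\xi,\xi\rangle|\leq\eps$ for all subtracial $\xi\in\H_Y$. Fix such an $n$.

For any $\xi\in\H_Y$, define $m_\xi\in L^1(N)_+$ by $\tau(m_\xi a)=\langle a\xi+\xi a,\xi\rangle$. Let $q=1_{[0,2]}(m_\xi)$. Then $q\xi q/\sqrt2$ is subtracial, and
\[
\|\xi-q\xi q\|^2\leq\tau(m_\xi(1-q))\leq2\tau((m_\xi-1)_+).
\]
Consequently,
\[
\langle T\xi,\xi\rangle\leq2\eps+2\|\xi\|\,\|\xi-q\xi q\|\leq2\eps+\delta\|\xi\|^2+\frac2\delta\max_{0\leq b\leq1}\tau((m_\xi-1)b).
\]
The quantities $\langle T\xi,\xi\rangle$, $\|\xi\|^2$ and $m_\xi$ are affine under $(\xi,\xi')\mapsto\sqrt t\,\xi\oplus\sqrt{1-t}\,\xi'$, and $b$ ranges over a weak-$*$ compact convex set. By the minimax theorem, a single $b$ works for all $\xi$. Taking $\xi=0$ gives $\tau(b)\leq\eps\delta$. Scaling $\xi$ gives
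\[
\langle T\xi,\xi\rangle\leq\delta\|\xi\|^2+2\delta^{-1}\tau(m_\xi b).
\]
The projection $p_+=1_{[0,\delta^2]}(b)$ thus has $\tau(1-p_+)\leq\delta^2$, and $\langle T\xi,\xi\rangle\leq5\delta\|\xi\|^2$ whenever $\xi=p_+\xi p_+$.

Define $p_-$ in the same way from $-T$, and let $p=p_+\wedge p_-$. The elements $y_{g,n}=r_np\,x_{g,n}\,p\,r_n$ have the required properties.
\end{proof}

We are ready to assemble the pieces.

\begin{proof}[Proof of Theorem \ref{T:rigid}]
Put $q_{v,a}=e-z_{v,H\setminus a}$. These projections are central in $Q_v$, and $\bigvee_aq_{v,a}=e$ by Lemma \ref{L:support}. Choose central projections $p_{v,a}\leq q_{v,a}$ of $Q_v$ with $\sum_ap_{v,a}=e$.

Let $v\sim w$. Then $\pi(\Gamma_w)\subset Q_v$, so the centre of $Q_v$ lies in $Q_w$. It therefore commutes with the centre of $Q_w$. It remains to show that $r=q_{v,a}q_{w,b}$ vanishes when $a\not\sim b$. Suppose that it does not, and note that $r\in Q_v\cap Q_w$.

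Let $Y$ and $\eta$ be given by Lemma \ref{L:array} for $b$. Since $a$ is not a neighbour of $b$, the set $Y$ has type $H\setminus a$. Fix a small $\delta>0$. Lemma \ref{L:expand}, applied to $v$, gives $\nu$, $y_{g,n}$ and maps $\Z_n=\sum\nu(g)y_{g,n}\otimes y_{g,n}^*$ with $\|\Z_n\|_Y\leq5\delta$ for most $n$.

Next, apply Lemma \ref{L:expand} to $w$ and $Y'=\Lambda/\Lambda_{H\setminus b}$, with arbitrarily small parameters. Because $\Gamma_v$ and $\Gamma_w$ commute, the resulting maps verify the hypothesis of Theorem \ref{T:amp} for the representation $r\pi$ of $\Gamma_v$ and the algebra $\P_{Y'}$. We use that theorem with $\alpha$ small in terms of $\delta$ and $\nu$, and view the coefficients of the maps it provides as vectors. For a suitable $n$, \emph{fixed from now on}, we obtain subtracial vectors $\xi_\ell\in L^2(N)\otimes\ell^2$, $\ell\geq1$, with
\[
\|\xi_\ell\|^2\geq\tau(r)/31,\qquad\|x_{g,n}\xi_\ell x_{g,n}^*-\xi_\ell\|\leq\delta\quad(g\in\operatorname{supp}\nu).
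\]
We may also assume that $\|\Z_n\|_Y\leq5\delta$, and that $\|y_{g,n}-x_{g,n}\|_2\leq4\delta$ on the support of $\nu$. Then
\begin{equation}\label{E:lower}
\langle\Z_n\xi_\ell,\xi_\ell\rangle\geq\tau(r)/31-9\delta.
\end{equation}
Let $\Phi$ be the elementary map with coefficients $\xi_\ell$, and put $\Lambda'=\Lambda_{H\setminus b}$. The part of $\xi_\ell$ with Fourier support in $g\Lambda'h$ has squared norm
\begin{equation}\label{E:escape}
\langle\Phi(\delta_{h^{-1}\Lambda'}),\delta_{g\Lambda'}\rangle_{\H_{Y'}}\leq2^{-\ell}.
\end{equation}

Let $N_0=\mathbb C\Lambda\odot R$. The vector $\xi=(\xi_\ell)_\ell$ in the ultrapower of $L^2(N)\otimes\ell^2$ is subtracial. So the closed span $\K$ of $N_0\xi N_0$ is a normal $N$-bimodule. Define an $R$-bimodular isometry $J:L^2(N)\to\H_Y$ by
\[
J(x\lambda_g)=\eta(g)\otimes x\lambda_g,\qquad x\in R.
\]
Then
\[
J(\lambda_sx\lambda_g\lambda_t)-\lambda_sJ(x\lambda_g)\lambda_t=(\eta(sgt)-s\eta(g))\otimes x\lambda_{sgt}.
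\]
By Lemma \ref{L:array} and \eqref{E:escape}, the ultrapower of $J\otimes1$ is an $N_0$-bimodule map on $\K$. Hence every elementary map $\Z$ with coefficients in $N_0$ has norm at most $\|\Z\|_Y$ on $\K$.

By Lemma \ref{L:wa} there are finitely supported multipliers on $\Lambda$ tending to $1$, with norms at most some $C$ depending only on $\Lambda$. Applying them to the coefficients of $\Z_n$ gives elementary maps over $N_0$ that converge strongly to $\Z_n$ on $\K$. By \eqref{E:pisier}, the norm of $\Z_n$ on $\K$ is at most $5C^2\delta$. Comparing with \eqref{E:lower} gives $\tau(r)/31\leq(9+5C^2)\delta$, which fails for small $\delta$.
\end{proof}

\section{The classification}\label{S:class}

We return to the groups $\Gamma_X$ of the introduction and prove a converse to Theorem \ref{T:rigid}. The graph $X\times H$ has $(x,a)\sim(y,b)$ when $x\sim y$ and $a\sim b$.

\begin{lemma}\label{L:converse}
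Let $X,H$ be finite graphs with $X\qto H$, and put $N=R\vt L(\Gamma_{X\times H})$. Then there are maps $U_j:L(\Gamma_X)\to N$ and $V_j:N\to L(\Gamma_X)$, of completely bounded norm at most $2$, such that $\|V_jU_j(y)-y\|_2\to0$ for every $y\in L(\Gamma_X)$.
\end{lemma}
\begin{proof}
Put $\Gamma=\Gamma_X$. Write $k_x$ and $k_{x,a}$ for the copies of $k\in K$ in the vertex groups, and let $q:\Gamma_{X\times H}\to\Gamma$ be the homomorphism $k_{x,a}\mapsto k_x$. The relations of a quantum homomorphism $(p_{x,a})$ show that
\[
\pi(k_x)=\sum_ap_{x,a}\otimes\lambda(k_{x,a})
\]
defines a unitary representation of $\Gamma$ in $R^\omega\odot\mathbb C\Gamma_{X\times H}$. The element $\pi(g)$ is supported on $q^{-1}(g)$.

Take $\varphi,D,\xi,\eta$ from Lemma \ref{L:local}. Let $\alpha,\beta$ run over the finitely many words of length at most $D$ in the letters $(x,a)$, and let $p_\alpha$ be the corresponding product of projections. If $n(g)\leq D$, then expanding a fixed reduced word for $g$ gives $\pi(g)=\sum_\alpha p_\alpha\otimes\lambda_\alpha(g)$, where each $\lambda_\alpha(g)$ is zero or a group unitary. Consider the contractive columns
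\[
A_\alpha(s)=\big(\xi_z(s)\lambda_\alpha(\hat z^{-1}s)\big)_z,\qquad B_\beta(t)=\big(\eta_z(t)\lambda_\beta(\hat z^{-1}t)\big)_z.
\]
Since $\pi(s^{-1}t)=\pi(\hat z^{-1}s)^*\pi(\hat z^{-1}t)$, we have
\[
\varphi(s^{-1}t)\pi(s^{-1}t)=\sum_{\alpha,\beta}p_\alpha^*p_\beta\otimes A_\alpha(s)^*B_\beta(t).
\]

Choose a linear lifting $(\theta_n)_n$ to $\ell^\infty(R)$ of the span of the $p_\alpha^*p_\beta$. Lift each $(p_{x,a})_a$ to partitions of unity by projections in $R$, and let $p_{\alpha,n}$ be the resulting products. The differences
\[
d_{\alpha\beta,n}=\theta_n(p_\alpha^*p_\beta)-p_{\alpha,n}^*p_{\beta,n}
\]
tend to $0$ in $2$-norm along $\omega$. So there are projections $f_n\in R$ with $\tau(f_n)\to1$ and $\|d_{\alpha\beta,n}f_n\|\to0$. Put $u(g)=(\theta_n\otimes\id)(\varphi(g)\pi(g))f_n$. Then
\begin{align*}
u(s^{-1}t)={}&\Big(\sum_\alpha p_{\alpha,n}\otimes A_\alpha(s)\Big)^*\Big(\sum_\beta p_{\beta,n}\otimes B_\beta(t)\Big)f_n\\
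&+\sum_{\alpha,\beta}d_{\alpha\beta,n}f_n\otimes A_\alpha(s)^*B_\beta(t).
\end{align*}
The columns in parentheses are contractions, because $\sum_\alpha p_{\alpha,n}\otimes\lambda_\alpha(g)$ is a product of unitaries. For most $n$ we thus have
\begin{equation}\label{E:fact}
u(s^{-1}t)=\sum_ia_i(s)^*b_i(t),\qquad\sum_ia_i(s)^*a_i(s)\leq2,\quad\sum_ib_i(t)^*b_i(t)\leq2,
\end{equation}
with $a_i(s),b_i(t)\in N$. Moreover, $\|u(g)\|_2\to|\varphi(g)|$ along $\omega$.

Use the basis $e_s=\delta_{s^{-1}}$ of $\ell^2(\Gamma)$, in which the $(s,t)$ entry of an element of $L(\Gamma)$ is its Fourier coefficient at $s^{-1}t$. Let $\iota:N\to N\vt L(\Gamma)$ be the normal embedding $x\lambda_h\mapsto x\lambda_h\otimes\lambda_{q(h)}$, $x\in R$. By \eqref{E:fact}, the map $\lambda_g\mapsto u(g)\otimes\lambda_g=\iota(u(g))$ extends normally with completely bounded norm at most $2$. So the same holds for $U(\lambda_g)=u(g)$.

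Define $S,T:\ell^2(\Gamma)\to\ell^2(L^2(N))\otimes\ell^2(\Gamma)$ by $Se_s=(a_i(s)^*)_i\otimes e_s$ and $Te_t=(b_i(t)^*)_i\otimes e_t$. Put $V(y)=S^*(1\otimes\iota(y))T$. The $(s,t)$ entry of $V(y)$ is $\tau(u(s^{-1}t)^*y)$, so $V$ maps $N$ into $L(\Gamma)$. We have $\|V\|_{cb}\leq2$ and $VU(\lambda_g)=\|u(g)\|_2^2\lambda_g$. Letting $\varphi\to1$ and choosing $n$ accordingly completes the proof.
\end{proof}

We can now prove the results announced in the introduction.

\begin{proof}[Proof of Theorem \ref{T:A}]
(1) Suppose that $\M(G)\preceq\M(H)$. Since $G$ is one of the pieces of $\widehat G$, we have $L(\Gamma_G)\preceq\M(H)$. Theorem \ref{T:rigid}, with $X=\widehat H$, gives a quantum homomorphism in a corner of $\M(H)^\omega$. The group $\Gamma_{\widehat H}$ is residually finite, so $\M(H)$ embeds in $R^\omega$. Hence so does every separably generated subalgebra of that corner, and $G\qto H$.

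Conversely, suppose that $G\qto H$. Each finite subgraph $X$ of $\widehat G$ maps to $G$, so $X\qto H$. Also, $X\times H$ is isomorphic to one of the pieces of $\widehat H$. Tensor the maps of Lemma \ref{L:converse} with $\id_R$, compose them with conditional expectations, and let $X$ increase. We obtain maps $U_j:\M(G)\to\M(H)$ and $V_j:\M(H)\to\M(G)$, of completely bounded norm at most $2$, such that $V_jU_j\to\id$ in the point weak-$*$ topology. The maps $(U_j)_j$ and $(y_j)\mapsto\lim_\omega V_j(y_j)$ show that $\M(G)\preceq\ell^\infty(\M(H))$. Finally, $\ell^\infty(\M(H))\preceq\M(H)\vt R\cong\M(H)$.

(2) By Pe{\l}czy\'nski's decomposition method, if $E\preceq F\preceq E$ and $E$ is completely isomorphic to $\ell^\infty(E)$, then $E$ and $F$ are completely isomorphic. Under the hypothesis on the graphs, part (1) lets us apply this with $E=\ell^\infty(\M(H))$, and with $F=\M(G)$ or $F=\M(H)$. The other implication is contained in (1).

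(3) Pisier \cite[Section 1]{Pis2} proved that a non-nuclear QWEP von Neumann algebra with separable predual and the weak-$*$ bounded approximation property is isomorphic to $B(\ell^2)$ as a Banach space. The factor $\M(G)$ is QWEP because it embeds in $R^\omega$, and it has the approximation property by Lemma \ref{L:wa}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:B}]
Replacing each factor of $\Lambda$ by its free product with $\mathbb F_2$, we may assume that the factors are icc. Theorem \ref{T:rigid} gives a quantum homomorphism from the complete graph on $m$ vertices to the complete graph on $n$ vertices. All its projections commute. Evaluating them at a character gives an ordinary homomorphism, so $m\leq n$. This argument only requires $L(\Gamma)\preceq L(\Lambda)^\infty$. The assertion on $C^*$-algebras therefore follows from Lemmas \ref{L:cstar} and \ref{L:wa}.
\end{proof}

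The invariant in the last theorem is the vector chromatic number, whose monotonicity under quantum homomorphisms is familiar from the theory initiated in \cite{MR}.

\begin{proof}[Proof of Theorem \ref{T:C}]
Let the vertices of $X_t$ form a countable dense subset of the sphere $S^3\subset\mathbb R^4$, with $x\sim y$ when $\langle x,y\rangle<-t$. Let $0<\gamma<t$. Let $H$ be a sufficiently fine finite net in $S^3$, with $a\sim b$ when $\langle a,b\rangle<-\gamma$. A nearest point map is then a homomorphism $X_t\to H$. So $(*)$ holds, and the Banach space assertion follows as in Theorem \ref{T:A}.

Let $1/2<s<\beta<\gamma<t<3/4$. By Lemmas \ref{L:cstar} and \ref{L:wa}, it suffices to rule out $L(\Gamma_{X_s})\preceq L(\Gamma_{X_t})^\infty$. Suppose that this holds. Choose a finite net $G\subset X_s$ and a Borel nearest point map $v:S^3\to G$ such that $v(x)\sim v(y)$ whenever $\langle x,y\rangle=-\beta$. Theorem \ref{T:rigid} gives a quantum homomorphism from $G$ to $H$ in a tracial algebra $A$. The unit vectors
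\[
f(x)=\sum_{a\in H}p_{v(x),a}\otimes a\in L^2(A)\otimes\mathbb C^4
\]
satisfy $\langle f(x),f(y)\rangle\leq-\gamma$ whenever $\langle x,y\rangle=-\beta$.

Write $\cos\theta=-\beta$, where $0<\theta<\pi$. Averaging over the points at angle $\theta$ is a self-adjoint operator on $L^2(S^3)$ with eigenvalues $\sin(k\theta)/(k\sin\theta)$, $k\geq1$. The first two are $1$ and $-\beta$. The others have modulus at most $(3\sqrt{1-\beta^2})^{-1}\leq\beta$. Hence the mean of $\langle f(x),f(y)\rangle$ over pairs at angle $\theta$ is at least $-\beta$. This contradicts $\beta<\gamma$.
\end{proof}

The relation $\qto$ in Theorem \ref{T:A} cannot be replaced by the existence of an ordinary homomorphism, nor by any other decidable condition.

\begin{example}
Let $T$ be the triangle. For homomorphisms to $T$, the commutation condition is automatic \cite{Ji}: if $(p_a)$ and $(q_a)$ are partitions of unity with $p_aq_a=0$ for $a=1,2,3$, then $p_1q_2p_3=p_1(1-q_1-q_3)p_3=0$, and likewise for the other indices. So $G\qto T$ says exactly that $G$ has an approximate quantum $3$-colouring. This property is undecidable, by work of Harris \cite{Har} and of Culf and Mastel \cite{CM} based on $\mathrm{MIP}^*=\mathrm{RE}$. By Theorem \ref{T:A}, it holds exactly when $\M(G\sqcup T)$ is completely isomorphic to $\M(T)$. Thus no algorithm decides, from a finite graph $G$, whether $\M(G)$ is completely isomorphic to $\M(T)$.
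\end{example}

We end with two questions that our methods leave open. Property (T) is essential in Theorem \ref{T:amp}, and we do not know whether $L(\mathbb F_2)$ and $L(\mathbb F_2\times\mathbb F_2)$ are completely isomorphic. Also, for reduced $C^*$-algebras we have obtained only the obstruction, and we do not know whether quantum homomorphisms in both directions produce a complete isomorphism there.

\end{document}
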